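% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\NoBlackBoxes
\topmatter
\title
The optimal modulus of continuity for invariant densities of expanding maps
\endtitle

\abstract
Given a modulus of continuity $\omega$, we prove that all expanding maps with $\omega$-continuous derivative preserve an absolutely continuous probability measure if and only if $\int_0^1\omega(t)^2\log(1/t)\,dt/t<\infty$.
This condition is strictly weaker than Dini's, which turns out to be the exact condition for boundedness of the density.
The counterexamples live on the circle and are built from almost invariant events of Poisson type.
We also show that Ruelle's operator has a positive eigenfunction in every $L^p$, $p<\infty$, whenever the potential satisfies $\sum_n n(\operatorname{var}_n\varphi)^2<\infty$.
\endabstract
\endtopmatter

\document

\head 0. Introduction\endhead

In what follows, $M$ is a closed connected manifold and $\omega$ is a modulus of continuity, that is, a continuous, concave, nondecreasing function on $[0,\infty)$ that vanishes exactly at $0$.
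A $C^1$ map $T:M\to M$ is {\it expanding} if, in some Riemannian metric, it stretches all tangent vectors by a factor at least $\lambda>1$.
It is {\it of class $C^{1,\omega}$} if its derivative has modulus of continuity $C\omega$ in charts.
By an {\it a.c.i.p.} we mean a $T$-invariant probability measure that is absolutely continuous with respect to volume.

Krzy\.zewski and Szlenk \cite{KrSz} proved that every $C^2$ expanding map has an a.c.i.p.
This remains true, with a continuous positive density, in the class $C^{1,\omega}$ under the Dini condition
$$
\int_0^1\frac{\omega(t)}t\,dt<\infty
\tag0-1
$$
(see \cite{FaJi}).
In the opposite direction, G\'ora and Schmitt \cite{GoSc} found a piecewise $C^1$ expanding interval map without a.c.i.p. whose derivative has modulus $1/\log(1/t)$.
The aim of this paper is to close the gap between these results.
The threshold is not \thetag{0-1} but
$$
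\int_0^1\frac{\omega(t)^2\log(1/t)}t\,dt<\infty.
\tag0-2
$$

\proclaim{Theorem 0.1}
\roster
\item"\rom{(i)}" If \thetag{0-2} holds, then every expanding map of $M$ of class $C^{1,\omega}$ has an ergodic a.c.i.p. equivalent to volume.
Its density $h$ and the reciprocal $1/h$ belong to $L^p$ for all $p<\infty$.
\item"\rom{(ii)}" If \thetag{0-2} fails, then for each integer $D\ge2$ there are expanding circle maps of class $C^{1,\omega}$, arbitrarily $C^1$-close to $x\mapsto Dx$, that have no a.c.i.p.
\endroster
\endproclaim

As far as we know, both parts are new already on the circle.
Taking products with linear maps extends (ii) to tori of every dimension.
Condition \thetag{0-1} implies \thetag{0-2}, since it makes $\omega(t)\log(1/t)$ bounded.
The converse is false.
If, for small $t$,
$$
\omega(t)=\frac1{\log(1/t)\,(\log\log(1/t))^{\alpha}},
$$
then \thetag{0-1} means $\alpha>1$, whereas \thetag{0-2} means $\alpha>1/2$.

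It is known that a $C^1$-generic expanding map has no a.c.i.p. \cite{Qu}, \cite{AvBo}.
On the other hand, Ounesli \cite{Ou} showed that every modulus occurs for some expanding circle map that does have one.
Neither result decides for which $\omega$ the whole class $C^{1,\omega}$ has this property.
The Dini condition is also the standing hypothesis in recent work on SRB measures in low regularity \cite{Bo}, \cite{DiGaTo}.
Our construction shows what it is needed for.

\proclaim{Corollary 0.2}
All expanding circle maps of class $C^{1,\omega}$ have an a.c.i.p. with bounded density if and only if \thetag{0-1} holds.
\endproclaim

We deduce Theorem~0.1(i) from a statement about transfer operators.
Let $\Cal A$ be a finite alphabet and let $\sigma$ be the shift on $\Sigma:=\Cal A^{\Bbb Z_+}$.
For a continuous $\varphi:\Sigma\to\Bbb R$, put
$$
\Cal L_\varphi f(x):=\sum_{a\in\Cal A}e^{\varphi(ax)}f(ax),
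$$
and let $\operatorname{var}_n\varphi$ be the largest oscillation of $\varphi$ on a cylinder of length $n$.
Ruelle's theorem, in the form due to Walters \cite{Wa}, gives a continuous positive eigenfunction when $\sum_n\operatorname{var}_n\varphi<\infty$.

\proclaim{Theorem 0.3}
Let $\sum_{n}n(\operatorname{var}_n\varphi)^2<\infty$, and let $m$ be a probability measure with $\Cal L_\varphi^*m=\kappa m$.
Then there is an ergodic $\sigma$-invariant probability measure $\mu=hm$ with $h,1/h\in L^p(m)$ for all $p<\infty$.
In particular, $\Cal L_\varphi h=\kappa h$ almost everywhere.
\endproclaim

Weaker conditions than summability were known to give uniqueness of Gibbs measures and of $g$-measures \cite{Be}, \cite{JoOb}, but those results do not produce a density.
Eigenfunctions beyond summable variations were obtained in \cite{JoObPo} and \cite{EFMV} for Dyson potentials and related classes, using structure that a bound on the variations does not provide.

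The proof starts from an idea of Danilenko and Kosloff \cite{DaKo}.
They obtain quasi-invariant measures as formal infinite products of independent densities.
Each factor is a function of the number of Poisson points in a F{\o}lner set.
The expected number of points stays bounded, so a translation rarely changes the factor.

In Section~1 we reproduce this on the circle.
The Poisson points become the visits of an orbit to an interval of length about $1/L$, and the F{\o}lner set is the time interval $[0,L)$.
A factor of amplitude $a$ made in this way changes the derivative of the map by only $O(a/L)$, at the spatial scale $e^{-CL}$.
Thus $\omega$ allows amplitudes $a_k\approx L_k\omega(e^{-CL_k})$ along a geometric sequence $(L_k)$.
In Section~2 we choose such amplitudes.
The product is singular when $\sum_ka_k^2=\infty$, which corresponds to the failure of \thetag{0-2}.

Sections~3 and 4 show that this picture is the general one.
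For any potential as in Theorem~0.3, the density is controlled by a product of factors, one for each scale.
These factors are close enough to independent for square summability to suffice.

Several other ideas are borrowed.
Conjugating a linear map by the distribution function of a quasi-invariant measure goes back to Bruin and Hawkins \cite{BrHa}; see also \cite{Ko}.
The singularity test in Section~2 is the classical one for Riesz products \cite{Zy}.
Expressing the eigenfunction through the interaction of two half-lines is the approach of \cite{JoObPo} and \cite{EFMV}.
The martingale decomposition in Section~4 is McLeish's \cite{Mc}.

\head 1. Preliminaries and general construction\endhead

We write $\|\cdot\|$ for the supremum norm and $\mu(f)$ for $\int f\,d\mu$.
The average of $f$ over the first $N$ iterates of the transformation at hand is denoted by $A_Nf$.
The letter $\sigma$ also denotes the shift on $\Cal A^{\Bbb Z}$, and $[w]$ is the cylinder of the word $w$ starting at coordinate $0$.

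\subhead Transfer operators\endsubhead
Subtracting $\log\kappa$ from $\varphi$ does not change the variations, so we may always assume that $\Cal L_\varphi^*m=m$.
This means that
$$
m[aw]=\int_{[w]}e^{\varphi(ax)}\,dm(x)
\tag1-1
$$
for each letter $a$ and each word $w$.
In particular, all cylinders have positive measure.
A measure $hm$ is $\sigma$-invariant exactly when $\Cal L_\varphi h=h$ almost everywhere.

The next lemma passes from manifolds to the full shift.
The coding is not required to be injective almost everywhere.

\proclaim{Lemma 1.1}
Let $T$ be an expanding map of $M$ with Jacobian $J:=|\det T'|$, and let $\operatorname{vol}$ be the normalized volume.
There are an alphabet $\Cal A$, a continuous surjection $\pi:\Sigma\to M$ and a probability measure $m$ on $\Sigma$ such that:
\roster
\item"\rom{(i)}" $\pi\circ\sigma=T\circ\pi$, and $\pi$ maps cylinders of length $n$ to sets of diameter $O(\lambda^{-n})$;
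\item"\rom{(ii)}" $\pi_*m=\operatorname{vol}$ and $\Cal L_\varphi^*m=m$ for $\varphi:=-\log J\circ\pi$.
\endroster
\endproclaim

\demo{Proof}
Let $p:\widetilde M\to M$ be the universal cover.
A lift $\widetilde T$ of $T$ is a diffeomorphism whose inverse is a $\lambda^{-1}$-contraction.
Fix $z_0\in\widetilde M$ and choose lifts $y_a$, $a\in\Cal A$, of the points of $T^{-1}(pz_0)$.
Then $\widetilde Ty_a=\gamma_az_0$ for some deck transformations $\gamma_a$.
Put $f_a:=\widetilde T^{-1}\gamma_a$.
The maps $pf_a$ are lifts of $p$ through the covering $T$.
They differ at $z_0$, hence everywhere.
So, for every $z\in\widetilde M$, the points $pf_a(z)$ list the $T$-preimages of $pz$ without repetition.

Define $\pi(x):=p\big(\lim_nf_{x_0}\circ\cdots\circ f_{x_n}(z_0)\big)$.
Then (i) holds.
Given $y\in M$, lift $T^ny$ to a point $z$ within distance $\operatorname{diam}M$ of $z_0$.
We have $y=pf_{x_0}\cdots f_{x_{n-1}}(z)$ for some word, so $y$ is within $O(\lambda^{-n})$ of the compact set $\pi(\Sigma)$.
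Hence $\pi$ is onto.

Let $\Cal L_Tf(y):=\sum_{Ty'=y}f(y')/J(y')$.
Then $\Cal L_T^*\operatorname{vol}=\operatorname{vol}$ and $\Cal L_\varphi(f\circ\pi)=(\Cal L_Tf)\circ\pi$.
Therefore $\Cal L_\varphi^*$ preserves the nonempty compact convex set of probability measures that project to $\operatorname{vol}$.
Take for $m$ a fixed point.
\qed
\enddemo

\subhead Positive matrices and Markov measures\endsubhead
For a square matrix $P$ with positive entries, let
$$
\Delta(P):=\max_{a,a',b,b'}\log\frac{P(a,b)P(a',b')}{P(a,b')P(a',b)}.
$$

\proclaim{Fact 1.2 (\cite{Bi}, \cite{Se, Chapter~3})}
The number $\tanh(\Delta(P)/4)$ is submultiplicative in $P$.
Consequently, $\Delta(PQ)\le\Delta(P)$ and $\Delta(P^2)\le2\log\cosh(\Delta(P)/2)$.
\endproclaim

\definition{Definition 1.3}
Let $P$ be a positive matrix indexed by $\Cal A^n$.
A $\sigma$-invariant probability measure $\mu$ on $\Cal A^{\Bbb Z}$ is {\it represented by $P$} if there are positive vectors $\ell,r$ such that
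$$
\mu[a_0\dots a_s]=\ell(a_0)P(a_0,a_1)\cdots P(a_{s-1},a_s)r(a_s)
$$
for all $s\ge0$ and $a_0,\dots,a_s\in\Cal A^n$.
\enddefinition

Summing over the first or the last block shows that $\ell P=\ell$, $Pr=r$ and $\sum_a\ell(a)r(a)=1$.

\proclaim{Lemma 1.4}
Let $\mu$ be represented by $P$, and put $\Delta:=\Delta(P^2)$.
\roster
\item"\rom{(i)}" If $U$ depends on the coordinates $j<t$ and $V$ on the coordinates $j\ge t+n$, then
$$
|\operatorname{Cov}_\mu(U,V)|\le(e^\Delta-1)\sqrt{\operatorname{Var}_\mu U\,\operatorname{Var}_\mu V}.
$$
\item"\rom{(ii)}" Let $\mu'$ be represented by a matrix $Q$ of the same size, with $|\log(Q/P)|\le\varepsilon$ entrywise.
Then for all $a,b\in\Cal A^n$,
$$
\Big|\log\frac{\mu'[ab]}{\mu[ab]}\Big|\le3\Delta+3\Delta(Q^2)+7\varepsilon.
$$
\endroster
\endproclaim

\demo{Proof}
The eigenvector equations give
$$
\frac{P^2(a,b)}{r(a)\ell(b)}=\frac{\sum_{a',b'}\ell(a')r(b')P^2(a,b)P^2(a',b')}{\sum_{a',b'}\ell(a')r(b')P^2(a,b')P^2(a',b)}\in[e^{-\Delta},e^\Delta].
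\tag1-2
$$
In (i) we may take $t=n$.
The joint law of the blocks with indices $\le0$ and the blocks with indices $\ge2$ has density $P^2(a_0,a_2)/(r(a_0)\ell(a_2))$ with respect to the product of their laws.
So (i) follows from \thetag{1-2}.

For (ii), fix a block $o$.
By \thetag{1-2}, $\mu[ab]$ differs from
$$
P^2(o,a)\,P(a,b)\,P^2(b,o)/P^2(o,o)
$$
by a factor at most $e^{3\Delta}$.
The analogous statement holds for $\mu'$ and $Q$.
The two displayed expressions differ from each other by a factor at most $e^{7\varepsilon}$.
\qed
\enddemo

\subhead Martingales\endsubhead
We need one concentration inequality.

\proclaim{Fact 1.5 \cite{Az}}
If $Y_1,\dots,Y_n$ are martingale differences and $|Y_i|\le c_i$, then
$\Bbb E\exp(t\sum_iY_i)\le\exp(t^2\sum_ic_i^2/2)$ for every real $t$.
\endproclaim

\subhead Almost invariant polynomials\endsubhead
Fix an integer $D\ge2$ and let $Ex:=Dx$ on $\Bbb T=\Bbb R/\Bbb Z$.
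Until the end of Section~2, $C$ denotes constants depending only on $D$, and unspecified integrals and $L^p$-norms refer to Lebesgue measure $\operatorname{Leb}$.
The set $V$ in the next proof is the counterpart of the event, used in \cite{DaKo}, that a F{\o}lner set contains no Poisson point.

\proclaim{Lemma 1.6}
There is $c>0$ such that, for every sufficiently large power $L$ of $D$, some real trigonometric polynomial $v$ satisfies
$$
\|v\|\le1,\quad\int v=0,\quad\int v^2\ge c,\quad\|v\circ E-v\|\le C/L,\quad\deg v\le D^{4L}.
$$
\endproclaim

\demo{Proof}
Write $L=D^{r-1}$.
Let $B$ be the set of points whose first $r$ digits in base $D$ are $10\dots0$.
Then $\operatorname{Leb}(B)=1/(DL)$.
The sets $B$ and $E^{-j}B$ are disjoint for $0<j<r$ and independent for $j\ge r$.
Hence the number of visits $N:=\sum_{j=0}^{L-1}1_B\circ E^j$ satisfies $\int N=1/D$ and $\int N^2\le1/D+1/D^2$.
By the Markov and Cauchy--Schwarz inequalities,
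$$
\frac1{D+1}\le\operatorname{Leb}(N>0)\le\frac1D.
$$
Put $V:=\{N=0\}$, $\chi:=1_V-\operatorname{Leb}(V)$ and $b:=(2D+2)^{-1/2}$.
Then $\|\chi\|_2\ge b$.

Since $V\triangle E^{-1}V\subset B\cup E^{-L}B$, we have $\|\chi\circ E^j-\chi\|_2^2\le j/L$.
Therefore $\|A_K\chi-\chi\|_2\le b/4$ for $K:=\lfloor b^2L/16\rfloor$.

The function $\chi$ has at most $D^{2L}$ jumps, so $\|\chi(\cdot+z)-\chi\|_1\le D^{2L}|z|$.
The Fej\'er kernel of order $Q$ has first absolute moment $O(Q^{-1}\log Q)$.
Thus the Fej\'er mean $\chi'$ of $\chi$ of order $D^{3L}$ satisfies $\|\chi'-\chi\|_2\le b/4$ when $L$ is large.
It also has mean zero and $\|\chi'\|\le1$.

Take $v:=A_K\chi'$.
Then $\|v-\chi\|_2\le b/2$, so $\int v^2\ge b^2/4$.
Finally, $v\circ E-v=(\chi'\circ E^K-\chi')/K$ and $\deg v\le D^{3L+K}$.
\qed
\enddemo

\subhead General construction\endsubhead
Fix a large integer $k_0$.
In this subsection and in Section~2, the index $k$ runs over the integers $k\ge k_0$.
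Put $L_k:=D^{4k}$, let $v_k$ be given by Lemma~1.6 for $L=L_k$, and set
$$
u_k:=v_k\circ E^{L_k},\qquad q_k:=\int u_k^2\in[c,1].
$$
The frequencies of $u_k$ are nonzero multiples of $D^{L_k}$, of modulus at most $D^{5L_k}$.

Let $p_k$ be polynomials of degree at most $2$.
Since $L_n\ge16L_{n-1}$, the trigonometric polynomial $\prod_{k<n}p_k(u_k)$ has degree less than $D^{L_n}/2$.
By induction on $n$,
$$
\int\prod_{k\le n}p_k(u_k)=\prod_{k\le n}\int p_k(u_k).
\tag1-3
$$

The parameters of the construction are numbers $a_k\in[0,1/2]$.
Define
$$
\rho_n:=\prod_{k\le n}(1+a_ku_k),\qquad H_n(x):=\int_0^x\rho_n,\qquad T_n:=H_n\circ E\circ H_n^{-1}.
$$
We have $2^{-n}\le\rho_n\le2^n$, and $\int\rho_n=1$ by \thetag{1-3}.
So $H_n$ is a circle diffeomorphism.
For $n=k_0-1$ the product is empty and $T_n=E$.
Put $w_k:=\log(1+a_ku_k)$ and $g_n:=\log T_n'-\log T_{n-1}'$.

\proclaim{Lemma 1.7}
We have $g_n=0$ if $a_n=0$, and in all cases
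$$
\|g_n\|\le Ca_n/L_n,\qquad\operatorname{Lip}(g_n)\le C2^nD^{5L_n}.
\tag1-4
$$
The maps $T_n$ converge in $C^1$ to a map $T$, and $T\to E$ in $C^1$ as $k_0\to\infty$, uniformly in the parameters.
The maps $H_n$ converge uniformly to a homeomorphism $H$ such that $H\circ E=T\circ H$ and
$$
\log T'\circ H=\log D+\sum_k(w_k\circ E-w_k).
\tag1-5
$$
\endproclaim

\demo{Proof}
Let $\theta_n:=\sum_{k\le n}(w_k\circ E-w_k)$.
The chain rule gives $\log T_n'=\log D+\theta_n\circ H_n^{-1}$.
By Lemma~1.6 and Bernstein's inequality,
$$
\|w_k\circ E-w_k\|\le Ca_k/L_k,\qquad\operatorname{Lip}(\theta_n)\le CD^{5L_n}.
\tag1-6
$$
Since $\operatorname{Lip}(H_n^{-1})\le2^n$, the second estimate in \thetag{1-4} follows.

All frequencies of $\rho_n-\rho_{n-1}=a_n\rho_{n-1}u_n$ have modulus at least $D^{L_n}/2$.
Integrating the Fourier series and applying the Cauchy--Schwarz inequality, we get
$$
\|H_n-H_{n-1}\|\le Ca_n2^nD^{-L_n/2}.
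$$
Hence $\|H_n^{-1}-H_{n-1}^{-1}\|\le Ca_n4^nD^{-L_n/2}$, and
$$
\align
\|g_n\|&\le\|\theta_n-\theta_{n-1}\|+\operatorname{Lip}(\theta_{n-1})\|H_n^{-1}-H_{n-1}^{-1}\|\\
&\le Ca_n/L_n+Ca_n4^nD^{5L_{n-1}-L_n/2}\le Ca_n/L_n.
\endalign
$$
This proves \thetag{1-4}.
As $T_n(0)=0$, the maps $T_n$ converge in $C^1$, and $\|\log T'-\log D\|\le C\sum_k1/L_k$.

Work now with lifts to $\Bbb R$.
The limit $H$ is continuous and nondecreasing, with $H(x+1)=H(x)+1$ and $H(Dx)=T(H(x))$.
If $H$ were constant on an interval $I$, it would be constant on every $D^nI$, which is impossible.
So $H$ is a homeomorphism.
Formula \thetag{1-5} is the limit of $\log T_n'\circ H_n=\log D+\theta_n$.
\qed
\enddemo

We take $k_0$ so large that $T$ is expanding.
Let $\nu$ be the measure with distribution function $H$, that is, the weak limit of $\rho_n\operatorname{Leb}$.
Then $H$ is an isomorphism of $(\Bbb T,\nu,E)$ onto $(\Bbb T,\operatorname{Leb},T)$.
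So the a.c.i.p.'s of $T$ correspond to the $E$-invariant probability measures that are absolutely continuous with respect to $\nu$.
There is only one candidate.

\proclaim{Lemma 1.8}
If $\mu\ll\nu$ is an $E$-invariant probability measure, then $\mu=\operatorname{Leb}$.
\endproclaim

\demo{Proof}
By \thetag{1-5} and \thetag{1-6},
$$
\|\log(T^n)'-n\log D\|\le\sum_k\min(2,Cn/L_k)=o(n).
$$
If $I$ is a $D$-adic interval of generation $n$, then $T^n$ maps $H(I)$ once around the circle.
Hence $\nu(I)\le e^{o(n)}\operatorname{Leb}(I)$, uniformly in $I$.

Fix a continuous function $f$ and $\eta>0$.
Let $G_n$ be the union of the intervals of generation $n$ that meet the set $\{|A_nf-\int f|>\eta\}$.
Approximating $f$ uniformly by a function of finitely many digits and using large deviations for independent digits, we see that $\operatorname{Leb}(G_n)$ decays exponentially.
Therefore $\nu(G_n)$ does too.
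By the Borel--Cantelli lemma, $A_nf\to\int f$ at $\nu$-almost every point.
It follows that $\mu(f)=\mu(A_nf)\to\int f$.
\qed
\enddemo

\head 2. Expanding maps without invariant densities\endhead

We now adapt the amplitudes to $\omega$.
The following theorem contains Theorem~0.1(ii).
Together with the classical result under \thetag{0-1}, it also gives Corollary~0.2.

\proclaim{Theorem 2.1}
Let $s_k:=D^{-6L_k}$ and $b_k:=\omega(s_k)-\omega(s_{k+1})$.
Put $a_k:=\min(1/2,L_kb_k)$ if $L_kb_k\ge2^{-k}$, and $a_k:=0$ otherwise.
Then the map $T$ of \S1 is of class $C^{1,\omega}$.
If \thetag{0-2} fails, it has no a.c.i.p.
If \thetag{0-1} fails, it has no a.c.i.p. with bounded density.
\endproclaim

\demo{Proof}
{\sl Step 1. The modulus of $T'$.}
Let $x,y\in\Bbb T$ be at distance $t>0$.
We split $\log T'=\log D+\sum_kg_k$ according to the size of $s_k$.
Since $a_k/L_k\le b_k$, the first estimate in \thetag{1-4} gives
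$$
\sum_{s_k\le t}|g_k(x)-g_k(y)|\le C\sum_{s_k\le t}b_k\le C\omega(t).
$$
Suppose that $s_k>t$ and $a_k\ne0$.
Then $\omega(s_k)\ge b_k\ge2^{-k}/L_k$, and concavity yields
$$
\omega(t)\ge t\,\omega(s_k)/s_k\ge t\,2^{-k}D^{6L_k}/L_k.
$$
By the second estimate in \thetag{1-4},
$$
|g_k(x)-g_k(y)|\le C4^kL_kD^{-L_k}\omega(t).
$$
These coefficients are summable, so $T$ is of class $C^{1,\omega}$.

{\sl Step 2. The size of the amplitudes.}
Let $p\in\{1,2\}$.
We have
$$
\int_{s_{k+1}}^{s_k}\frac{\omega(t)^p\log^{p-1}(1/t)}t\,dt\le C\big(L_k\omega(s_k)\big)^p,
\qquad
L_k\omega(s_k)=\sum_{j\ge k}D^{4(k-j)}L_jb_j.
$$
Convolution with a summable sequence preserves $\ell^p$.
Also, $(a_k)\in\ell^p$ implies $(L_kb_k)\in\ell^p$.
Consequently, $\sum_ka_k=\infty$ if \thetag{0-1} fails, and $\sum_ka_k^2=\infty$ if \thetag{0-2} fails.

{\sl Step 3. No a.c.i.p.}
Assume that $\sum_ka_k^2=\infty$.
By \thetag{1-3}, the functions $u_k$ are pairwise uncorrelated with respect to both $\operatorname{Leb}$ and $\nu$.
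Their means are $0$ and $a_kq_k$, respectively.
Hence, for large $n$,
$$
F_n:=\frac{\sum_{k\le n}a_ku_k}{\sum_{k\le n}a_k^2q_k}
$$
has mean $0$ for $\operatorname{Leb}$ and mean $1$ for $\nu$.
For both measures its variance is at most $(c^2\sum_{k\le n}a_k^2)^{-1}$, which tends to $0$.
Thus $\nu\perp\operatorname{Leb}$.
By Lemma~1.8, $T$ has no a.c.i.p.

{\sl Step 4. No bounded density.}
Assume that $\sum_ka_k=\infty$ and that $T$ has an invariant density bounded by $K$.
Lemma~1.8 then gives $\operatorname{Leb}\le K\nu$.
Test this inequality on the nonnegative function $\prod_{k\le n}(1-u_k)$.
By \thetag{1-3}, we obtain
$$
1\le K\prod_{k\le n}(1-a_kq_k),
$$
which is false for large $n$.
\qed
\enddemo

\head 3. Markov approximations of an eigenmeasure\endhead

From now on, $\varphi$ satisfies the hypothesis of Theorem~0.3, and $m$ is a probability measure with $\Cal L_\varphi^*m=m$.
The notation of the circle construction is no longer in use.
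We approximate $m$ by Markov measures and prove a quantitative ergodic theorem for their stationary versions.

Let $R:=200$ and $n_k:=R^k$ for $k\ge0$.
Define
$$
\varphi_k(x):=\log\frac{m[x_0\dots x_{n_k}]}{m[x_1\dots x_{n_k}]},\qquad
\psi_k:=\varphi_k-\varphi_{k-1},\qquad
\varepsilon_k:=n_k\|\psi_k\|,
$$
where $\varphi_{-1}:=0$.
By \thetag{1-1}, $\|\varphi_k-\varphi\|\le\operatorname{var}_{n_k}\varphi$.
So $\varepsilon_{k+1}\le2Rn_k\operatorname{var}_{n_k}\varphi$.
Since the variations decrease,
$$
(n_k\operatorname{var}_{n_k}\varphi)^2\le4\sum_{n_{k-1}<n\le n_k}n(\operatorname{var}_n\varphi)^2\qquad\text{for }k\ge1.
$$
Therefore
$$
\sum_k\varepsilon_k^2<\infty.
\tag3-1
$$

Fix $k$ and write $n=n_k$.
Let $Q_k$ be the matrix indexed by $\Cal A^n$ with entries
$$
Q_k(x_0\dots x_{n-1},\,x_1\dots x_n):=e^{\varphi_k(x)},
$$
all other entries being zero.
The matrix $P_k:=Q_k^n$ is positive, and $(m[a])_{a\in\Cal A^n}$ is a right fixed vector of $Q_k$.
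By the Perron--Frobenius theorem, $Q_k$ has a positive left fixed vector $h_k$ with $\sum_ah_k(a)m[a]=1$.
For $N\ge n$, put
$$
\aligned
m_k[x_0\dots x_{N-1}]&:=\exp\bigg(\sum_{j=0}^{N-n-1}\varphi_k(\sigma^jx)\bigg)m[x_{N-n}\dots x_{N-1}],\\
\mu_k[x_0\dots x_{N-1}]&:=h_k(x_0\dots x_{n-1})\,m_k[x_0\dots x_{N-1}].
\endaligned
\tag3-2
$$
The first formula defines a probability measure $m_k$ on $\Sigma$ that agrees with $m$ on cylinders of length at most $n_k$.
The second defines a $\sigma$-invariant probability measure, which we extend to $\Cal A^{\Bbb Z}$.
It is represented by $P_k$.
Set $\Delta_k:=\Delta(P_k^2)$.

\proclaim{Lemma 3.1}
There is $k_0$ such that, for all $k\ge k_0$:
\roster
\item"\rom{(i)}" $e^{\Delta_k}-1\le1/R$;
\item"\rom{(ii)}" $\mu_{k+1}[w]\le2\mu_k[w]$ for every word $w$ of length $2n_{k+1}$.
\endroster
\endproclaim

\demo{Proof}
Write words $a,b$ of length $n_{k+1}$ as $a_1\dots a_R$ and $b_1\dots b_R$, with blocks of length $n_k$.
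Put
$$
\alpha(a):=P_k(a_1,a_2)\cdots P_k(a_{R-1},a_R),\qquad
\widetilde P(a,b):=\alpha(a)P_k(a_R,b_1).
$$
Then $\mu_k$ is also represented by $\widetilde P$, with $\ell(a)=h_k(a_1)$ and $r(a)=\alpha(a)m[a_R]$.
Moreover, $\widetilde P^2(a,b)=\alpha(a)P_k^{R+1}(a_R,b_1)$.
By Fact~1.2,
$$
\Delta(\widetilde P^2)=\Delta(P_k^{R+1})\le\Delta(P_k^4)\le F(\Delta_k),\qquad
\text{where }F(t):=2\log\cosh(t/2).
$$
The numbers $\log P_{k+1}(a,b)$ and $\log\widetilde P(a,b)$ are the Birkhoff sums of length $n_{k+1}$ of $\varphi_{k+1}$ and $\varphi_k$ along $ab$.
So they differ by at most $\varepsilon_{k+1}$, and hence
$$
\Delta_{k+1}\le F(\Delta_k)+8\varepsilon_{k+1}.
$$

Both $F(t)$ and $t-F(t)$ are positive and increasing for $t>0$.
Fix $\eta>0$ and put $\delta:=(\eta-F(\eta))/2$.
For large $k$ we have $8\varepsilon_{k+1}\le\delta$.
Then $\Delta_k\ge\eta$ implies $\Delta_{k+1}\le\Delta_k-\delta$, while $\Delta_k<\eta$ implies $\Delta_{k+1}<\eta$.
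Thus $\Delta_k\to0$, which proves (i).
Claim (ii) now follows from Lemma~1.4(ii), applied to $\widetilde P$ and $P_{k+1}$.
\qed
\enddemo

We say that a function on $\Cal A^{\Bbb Z}$ has {\it span $n$} if it depends only on $n$ consecutive coordinates.
The bound in the next proposition is uniform in $l$, although the densities between the measures $\mu_l$ need not be uniformly bounded.

\proclaim{Proposition 3.2}
Let $k_0\le k<i\le l$, and let $u$ have span $2n_k$ and $\|u\|\le1$.
Then
$$
\int|A_{n_i}u-\mu_l(u)|\,d\mu_l\le32\cdot2^{k-i}.
\tag3-3
$$
Moreover, the measures $\mu_l$ converge weakly to an ergodic $\sigma$-invariant measure $\mu$.
\endproclaim

\demo{Proof}
For $i>k$, the function $U_i:=A_{n_i}u$ has span $2n_i$.

{\sl Step 1. The case $l=i$.}
We have
$$
U_{i+1}=\frac1R\sum_{t=0}^{R-1}U_i\circ\sigma^{tn_i}.
$$
Two summands whose indices differ by at least $3$ are separated by $n_i$ coordinates.
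There are at most $5R$ other ordered pairs of summands.
So Lemmas~1.4(i) and 3.1(i) give
$$
\operatorname{Var}_{\mu_i}U_{i+1}\le\frac6R\operatorname{Var}_{\mu_i}U_i.
$$
By Lemma~3.1(ii),
$$
\operatorname{Var}_{\mu_{i+1}}U_{i+1}\le\int(U_{i+1}-\mu_i(u))^2\,d\mu_{i+1}
\le2\operatorname{Var}_{\mu_i}U_{i+1}\le\frac1{16}\operatorname{Var}_{\mu_i}U_i.
$$
Since $\operatorname{Var}_{\mu_{k+1}}U_{k+1}\le1$, we conclude that
$$
\int|U_i-\mu_i(u)|\,d\mu_i\le4^{k+1-i}.
\tag3-4
$$

{\sl Step 2. Comparison of the means.}
The invariance of $\mu_{i+1}$, Lemma~3.1(ii) and \thetag{3-4} yield
$$
|\mu_{i+1}(u)-\mu_i(u)|\le\int|U_i-\mu_i(u)|\,d\mu_{i+1}\le8\cdot4^{k-i}.
$$
Summing over $i$, we get
$$
|\mu_l(u)-\mu_j(u)|\le11\cdot4^{k-j}\qquad\text{whenever }k<j\le l.
\tag3-5
$$
In particular, $\mu_l$ converges weakly to an invariant measure $\mu$.

{\sl Step 3. The general case.}
Put $s:=i-k$ and $f:=|U_i-\mu_i(u)|/2$.
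Then $f$ has span $2n_i$ and $0\le f\le1$.
Let $j:=\min(l,i+s)$.
Applying Lemma~3.1(ii) at most $s$ times and then \thetag{3-4}, we obtain
$$
\mu_j(f)\le2^s\mu_i(f)\le2\cdot2^{-s}.
$$
If $l>j$, we also apply \thetag{3-5} with $(f,i)$ in place of $(u,k)$.
In either case,
$$
\mu_l(f)\le2\cdot2^{-s}+11\cdot4^{-s}\le8\cdot2^{-s}.
$$
Since $|\mu_l(u)-\mu_i(u)|\le2\mu_l(f)$, inequality \thetag{3-3} follows.

Letting $l\to\infty$ in \thetag{3-3}, we see that $A_{n_i}u\to\mu(u)$ in $L^1(\mu)$ for every function $u$ of finitely many coordinates.
Hence $\mu$ is ergodic.
\qed
\enddemo

\head 4. Invariant densities beyond the Dini condition\endhead

The measure $\mu_l$ differs from $m_l$ through the terms of the potential that involve both negative and nonnegative coordinates.
The contribution of the $i$-th scale is
$$
W_i:=\sum_{j=1}^{n_i}\psi_i\circ\sigma^{-j}.
$$
We have $\|W_i\|\le\varepsilon_i$, and $W_i$ is measurable with respect to the $\sigma$-algebra $\Cal F_i$ generated by the coordinates in $[-n_i,n_i)$.
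Being a Birkhoff sum over a F{\o}lner set, $W_i$ is almost invariant.
For this reason it is nearly independent of the earlier scales, just as the factors in \S1 were.

\proclaim{Proposition 4.1}
Let $X^{(l)}:=\sum_{i=0}^l(W_i-\mu_l(W_i))$.
Then for every $p>0$,
$$
\sup_l\int e^{p|X^{(l)}|}\,d\mu_l<\infty.
$$
\endproclaim

\demo{Proof}
By \thetag{3-1}, we can choose $k_1\ge k_0$ such that $\tau:=(\sum_{i\ge k_1}\varepsilon_i^2)^{1/2}$ satisfies $e^{34p\tau}\le3/2$.
Fix $l$, and write $\Bbb E$ and $\Bbb P$ for expectation and probability with respect to $\mu_l$.
Put $X_i:=W_i-\Bbb EW_i$, so that $|X_i|\le2\varepsilon_i$.
The terms with $i<k_1$ are bounded independently of $l$.
It therefore suffices to show that
$$
\Bbb Ee^{p|S|}\le18,\qquad\text{where }S:=\sum_{i=k_1}^lX_i.
$$
We may assume that $\tau>0$.

{\sl Step 1. Near independence.}
Let $k_1\le k<i\le l$, and let $u$ be $\Cal F_k$-measurable with $\|u\|\le1$.
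By the invariance of $\mu_l$ and Proposition~3.2,
$$
|\Bbb E(uX_i)|=n_i\big|\Bbb E\big(((A_{n_i}u)\circ\sigma-\Bbb Eu)\,\psi_i\big)\big|\le32\,\varepsilon_i2^{k-i}.
$$
Thus $\Bbb E(X_i|\Cal F_k)$ has $L^1$-norm at most $32\,\varepsilon_i2^{k-i}$.
Its supremum norm is at most $2\varepsilon_i$.

Let $\Cal G_k:=\Cal F_k$ for $k\ge k_1$, and let $\Cal G_k$ be trivial for all integers $k<k_1$.
The two bounds give
$$
\|\Bbb E(X_i|\Cal G_{i-r})\|_2\le8\,\varepsilon_i2^{-r/2}\qquad\text{for }r\ge1\text{ and }k_1\le i\le l.
\tag4-1
$$

{\sl Step 2. Splitting the sum.}
Given an integer $q\ge1$, write $S=S'+S''$, where
$$
S':=\sum_i\big(X_i-\Bbb E(X_i|\Cal G_{i-q})\big),\qquad S'':=\sum_i\Bbb E(X_i|\Cal G_{i-q}).
$$
Within one residue class of $i$ modulo $q$, the summands of $S'$ are martingale differences bounded by $4\varepsilon_i$.
Apply Fact~1.5 to each class, and combine the $q$ classes by H\"older's inequality.
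This gives $\Bbb Ee^{tS'}\le e^{8qt^2\tau^2}$ for all real $t$.
Hence
$$
\Bbb P(|S'|>6\tau q)\le2e^{-36q/32}\le2\cdot2^{-q}.
$$

On the other hand,
$$
S''=\sum_{r\ge q}\sum_i\big(\Bbb E(X_i|\Cal G_{i-r})-\Bbb E(X_i|\Cal G_{i-r-1})\big),
$$
and only finitely many terms are nonzero.
For fixed $r$, the inner summands are orthogonal, and their norms obey the bound in \thetag{4-1}.
So
$$
\|S''\|_2\le8\tau\sum_{r\ge q}2^{-r/2}\le28\tau2^{-q/2}.
$$
By Chebyshev's inequality, $\Bbb P(|S''|>28\tau)\le2^{-q}$.

{\sl Step 3. Conclusion.}
We have shown that $\Bbb P(|S|>34\tau q)\le3\cdot2^{-q}$ for each $q\ge1$.
Therefore
$$
\Bbb Ee^{p|S|}\le\sum_{q\ge0}(3/2)^{q+1}\cdot3\cdot2^{-q}=18.
$$
The proposition is proved.
\qed
\enddemo

\demo{Proof of Theorem 0.3}
Fix $l$ and $N\ge n_l$.
By \thetag{3-2} and invariance, the $\mu_l$-measure of the cylinder $x_{-N}\dots x_{N-1}$ on the window $[-N,N)$ equals
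$$
h_l(x_{-N}\dots x_{-N+n_l-1})\exp\bigg(\sum_{j=-N}^{N-n_l-1}\sum_{i=0}^l\psi_i(\sigma^jx)\bigg)m[x_{N-n_l}\dots x_{N-1}].
$$
We sort the terms of the double sum into three groups.
\roster
\item"---" Those with $j<-n_i$ depend only on negative coordinates, as does the factor $h_l$.
\item"---" Those with $-n_i\le j\le-1$ add up to $\sum_{i\le l}W_i$, which is $X^{(l)}$ plus a constant.
\item"---" Those with $j\ge0$, together with the last factor, give $m_l[x_0\dots x_{N-1}]$.
\endroster
It follows that the projection of $e^{-X^{(l)}}\mu_l$ to $\Sigma$ is a multiple of $m_l$.

Regard $h_l$ as a function on $\Sigma$.
The projection of $\mu_l$ itself is $h_lm_l$.
Hence
$$
\frac1{h_l}=\frac{\Bbb E(e^{-X^{(l)}}|\Cal F^+)}{\Bbb Ee^{-X^{(l)}}},
$$
where $\Cal F^+$ is generated by the nonnegative coordinates and the expectations refer to $\mu_l$.
The denominator is at least $1$ by Jensen's inequality.
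By Proposition~4.1, it is at most some $K\ge1$ independent of $l$.
Using Jensen's inequality again, we get
$$
\max(h_l,1/h_l)\le K\,\Bbb E\big(e^{|X^{(l)}|}\big|\Cal F^+\big).
$$
So Proposition~4.1 provides, for every real $s$ with $|s|\ge2$, a constant $K_s$ such that
$$
\int h_l^s\,dm_l=\int h_l^{s-1}\,d\mu_l\le K_s\qquad\text{for all }l.
$$

Now fix $N$ and let $l$ be so large that $n_l\ge N$.
Then $m_l=m$ on cylinders of length $N$.
Since $t\mapsto t^s$ is convex on $(0,\infty)$,
$$
\sum_{w\in\Cal A^N}m[w]\bigg(\frac{\mu_l[w]}{m[w]}\bigg)^s\le K_s.
$$
Letting $l\to\infty$, we obtain the same inequality for the measure $\mu$ of Proposition~3.2, which we now restrict to $\Sigma$.

For $s\ge2$, this says that the martingale $\mu[x_0\dots x_{N-1}]/m[x_0\dots x_{N-1}]$ is bounded in $L^s(m)$.
Thus $\mu=hm$ with $h\in L^s(m)$, and the martingale converges to $h$ almost everywhere.
For $s\le-2$, Fatou's lemma gives $\int h^s\,dm\le K_s$.
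Finally, $\mu$ is invariant and ergodic by Proposition~3.2.
\qed
\enddemo

\demo{Proof of Theorem 0.1(i)}
Take $\pi$, $\varphi$ and $m$ from Lemma~1.1.
The function $\log J$ has modulus $O(\omega)$; this is the only use of the regularity of $T'$.
By Lemma~1.1(i) and the concavity of $\omega$, we have $\operatorname{var}_n\varphi=O(\omega(\lambda^{-n}))$.
Since
$$
(n-1)(\log\lambda)^2\,\omega(\lambda^{-n})^2\le\int_{\lambda^{-n}}^{\lambda^{1-n}}\frac{\omega(t)^2\log(1/t)}t\,dt,
$$
condition \thetag{0-2} implies the hypothesis of Theorem~0.3.

Let $\mu=hm$ be the measure given by that theorem.
Then $\pi_*\mu$ is $T$-invariant and ergodic.
Its density with respect to $\operatorname{vol}=\pi_*m$ is the conditional expectation of $h$ given $\pi$, taken with respect to $m$.
By Jensen's inequality, this density and its reciprocal belong to $L^p(\operatorname{vol})$ for all $p<\infty$.
\qed
\enddemo

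\Refs
\widestnumber\key{JoObPo}

\ref\key AvBo\by A. Avila and J. Bochi\paper A generic $C^1$ map has no absolutely continuous invariant probability measure\jour Nonlinearity\vol19\yr2006\pages2717--2725\endref

\ref\key Az\by K. Azuma\paper Weighted sums of certain dependent random variables\jour T\^ohoku Math. J.\vol19\yr1967\pages357--367\endref

\ref\key Be\by H. Berbee\paper Uniqueness of Gibbs measures and absorption probabilities\jour Ann. Probab.\vol17\yr1989\pages1416--1431\endref

\ref\key Bi\by G. Birkhoff\paper Extensions of Jentzsch's theorem\jour Trans. Amer. Math. Soc.\vol85\yr1957\pages219--227\endref

\ref\key Bo\by H. Boukhecham\paper SRB measures for hyperbolic attractor in low regularity\paperinfo arXiv:2205.15590\endref

\ref\key BrHa\by H. Bruin and J. Hawkins\paper Examples of expanding $C^1$ maps having no $\sigma$-finite invariant measure equivalent to Lebesgue\jour Israel J. Math.\vol108\yr1998\pages83--107\endref

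\ref\key DaKo\by A. I. Danilenko and Z. Kosloff\paper Krieger's type of nonsingular Poisson suspensions and IDPFT systems\paperinfo arXiv preprint, 2020\endref

\ref\key DiGaTo\by N. Ding, S. Gan and Y. Tong\paper SRB measures for $C^{1+\text{Dini}}$ diffeomorphisms\paperinfo arXiv:2607.13530\endref

\ref\key EFMV\by A. van Enter, R. Fern\'andez, M. Makhmudov and E. Verbitskiy\paper On an extension of a theorem by Ruelle to long-range potentials\paperinfo arXiv preprint, 2024\endref

\ref\key FaJi\by A. Fan and Y. Jiang\paper On Ruelle--Perron--Frobenius operators. I. Ruelle theorem\jour Comm. Math. Phys.\vol223\yr2001\pages125--141\endref

\ref\key GoSc\by P. G\'ora and B. Schmitt\paper Un exemple de transformation dilatante et $C^1$ par morceaux de l'intervalle, sans probabilit\'e absolument continue invariante\jour Ergodic Theory Dynam. Systems\vol9\yr1989\pages101--113\endref

\ref\key JoOb\by A. Johansson and A. \"Oberg\paper Square summability of variations of $g$-functions and uniqueness of $g$-measures\jour Math. Res. Lett.\vol10\yr2003\pages587--601\endref

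\ref\key JoObPo\by A. Johansson, A. \"Oberg and M. Pollicott\paper Continuous eigenfunctions of the transfer operator for Dyson models\paperinfo arXiv preprint, 2023\endref

\ref\key Ko\by Z. Kosloff\paper Conservative Anosov diffeomorphisms of $\Bbb T^2$ without an absolutely continuous invariant measure\jour Ann. Sci. \'Ec. Norm. Sup\'er.\vol54\yr2021\pages69--131\endref

\ref\key KrSz\by K. Krzy\.zewski and W. Szlenk\paper On invariant measures for expanding differentiable mappings\jour Studia Math.\vol33\yr1969\pages83--92\endref

\ref\key Mc\by D. L. McLeish\paper A maximal inequality and dependent strong laws\jour Ann. Probab.\vol3\yr1975\pages829--839\endref

\ref\key Ou\by H. Ounesli\paper On the existence of invariant absolutely continuous probability measures for $C^1$ expanding maps of the circle\paperinfo arXiv:2302.05339\endref

\ref\key Qu\by A. Quas\paper Most expanding maps have no absolutely continuous invariant measure\jour Studia Math.\vol134\yr1999\pages69--78\endref

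\ref\key Se\by E. Seneta\book Non-negative matrices and Markov chains\publ Springer\yr1981\endref

\ref\key Wa\by P. Walters\paper Ruelle's operator theorem and $g$-measures\jour Trans. Amer. Math. Soc.\vol214\yr1975\pages375--387\endref

\ref\key Zy\by A. Zygmund\book Trigonometric series\bookinfo Vol.~I, Chapter~V, \S7\publ Cambridge University Press\yr1959\endref

\endRefs
\enddocument
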